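\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Stochastic Completeness and Scalar Curvature]{Stochastic Completeness and Scalar Curvature in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58J65; Secondary 53C21}

\keywords{Stochastic completeness, explosion, scalar curvature, three-manifolds, ends, level sets}


\begin{abstract}
By theorems of Yau, Varopoulos and Hsu, a complete manifold is stochastically complete if its Ricci curvature is at least $-\kappa(r)^2$ with $\int^\infty dr/\kappa=\infty$. We prove that, in dimension three, the same bound on the scalar curvature suffices under a mild topological condition, which holds, for example, for $\R^3$ and for every irreducible manifold. The condition is also necessary: every other orientable three-manifold contains a tree of spheres and carries a complete, stochastically incomplete metric with scalar curvature bounded from below. In higher dimensions the statement already fails on $\R^n$.
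\end{abstract}

\maketitle

\section{Introduction}

A Riemannian manifold is \emph{stochastically complete} if Brownian motion on it almost surely runs forever. Otherwise the particle can reach infinity in finite time, and one speaks of \emph{explosion}. The purpose of this article is to decide when explosion is ruled out by a lower bound on the scalar curvature alone.

R. Azencott \cite{Az74} discovered that negative curvature can cause explosion on a geodesically complete manifold, and S.T. Yau \cite{Yau78} proved that a lower bound on the Ricci curvature prevents it. The sharp form of Yau's theorem is due to N. Varopoulos \cite{Var83} and P. Hsu \cite{Hsu89}: it suffices that $\Ric\geq-\kappa(r)^2$, where $r$ is the distance to a fixed point and $\kappa$ is a positive, continuous, non-decreasing function with
\begin{equation}\label{test}
\int^\infty\frac{dr}{\kappa(r)}=\infty.
\end{equation}
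These results are now understood through volume. A Ricci bound controls the growth of balls, and the criterion of A. Grigor'yan \cite{Gri86} then applies. R.K. Wojciechowski \cite{Woj11} compared this picture with the case of graphs, where explosion is produced by branching and can be suppressed by attaching dead ends. A volume criterion was later established there as well \cite{Fol14,HKS20}.

A lower bound on the scalar curvature gives no control of volume growth. Nevertheless, O. Munteanu and J. Wang have shown that it has consequences for potential theory in dimension three. Under topological finiteness assumptions, $\Scal\geq-6$ implies that the bottom of the spectrum is at most $1$ \cite{MW24}, and $\Scal\geq1$ implies parabolicity \cite{MW26}. The second result yields stochastic completeness when the scalar curvature is uniformly positive. The first does not, since a manifold whose spectrum starts at zero may explode. To our knowledge, the question was open even for metrics of non-negative scalar curvature on $\R^3$.

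We answer it for all orientable three-manifolds. Call an end \emph{spherical} if it has arbitrarily small neighborhoods bounded by a two-sphere. In Theorems \ref{main} and \ref{classification} we prove that the following statements about a connected, orientable, non-compact three-manifold $M$ are equivalent:
\begin{enumerate}
\item[(1)] Every complete metric on $M$ with $\Scal\geq-\kappa(r)^2$, where $\kappa$ satisfies (\ref{test}), is stochastically complete.
\item[(2)] Every complete metric on $M$ with scalar curvature bounded from below is stochastically complete.
\item[(3)] Outside of some compact set, every embedded two-sphere separates $M$, and $M$ has at most countably many spherical ends.
\end{enumerate}
Condition (3) holds if $M$ is irreducible, or if it has finite first Betti number and countably many ends. When it fails, $M$ contains a connected sum of three-spheres along a regular tree, and explosion can be produced by branching, as on graphs. The test (\ref{test}) is sharp. So is the dimension: for $n\geq4$, there are complete, stochastically incomplete metrics on $\R^n$ with $\Scal\geq1$.

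The proof replaces the volume bound by a positive solution $u$ of $\Delta u+h|\nabla u|=0$, with $h$ of the order of $\kappa$, such that $u^{1/6}$ has finite energy. Equations of this type were introduced into the study of scalar curvature by S. Hirsch, D. Kazaras and M. Khuri \cite{HKK22}, who extended the level set formula of D. Stern \cite{Ste22} to them. Letting $h$ become large near the boundary of a domain is an idea from \cite{Gro23,HKKZ}. Differential inequalities for the integral of $|\nabla u|^2$ over level sets of harmonic functions appear in \cite{AMO24,MW23}. What we add is the energy estimate for a small power of $u$, a choice of boundary values which allows infinitely many ends, and a criterion which converts the estimate into stochastic completeness.

\section{Stochastic Incompleteness and Ends}

Unless stated otherwise, manifolds are connected, non-compact and without boundary, and \emph{complete} means geodesically complete. We fix a point $o$, let $r(x)=d(x,o)$, and write $B_R$ for the ball of radius $R$ about $o$. The Laplacian $\Delta=-\dv\nabla$ is a positive operator. We denote by $X_t$ the minimal diffusion with semigroup $e^{-t\Delta}$ and by $\zeta$ its lifetime. The manifold is stochastically incomplete if and only if $\mathbb{P}_x(\zeta<\infty)>0$ for some, equivalently all, $x$. This is in turn equivalent to the existence of a bounded, positive solution of $(\Delta+1)v=0$, see \cite[Theorem 6.2]{Gri99}.

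If $\zeta<\infty$, then $X_t$ eventually leaves every compact set, so it converges to an end of $M$, which we denote by $X_{\zeta-}$. Recall that the ends form a compact metrizable space.

Let $M$ have dimension three. By a \emph{sphere} in $M$ we mean a smoothly embedded two-sphere. A sphere $S$ \emph{separates a set $B$ from an end $e$} if $M\setminus S$ has two components, one of which contains $B$ while the other is a neighborhood of $e$.

\begin{defn}
An end is \emph{spherical} if every compact set is separated from it by a sphere. An orientable three-manifold $M$ is \emph{spherically tame} if:
\begin{enumerate}
\item[(T1)] there is a compact set such that every sphere disjoint from it separates $M$;
\item[(T2)] $M$ has at most countably many spherical ends.
\end{enumerate}
\end{defn}

\begin{ex}
If $M$ is irreducible, then every sphere bounds a ball. Hence (T1) holds, and a spherical end can only be the sole end of $M$. Thus $M$ is spherically tame, however many ends it has.

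If $b_1(M)<\infty$, then $H_1(M;\R)$ is generated by loops in a compact set. A sphere disjoint from this set has zero intersection number with every loop, so it separates. Thus $M$ is spherically tame if, in addition, it has countably many ends. This covers contractible manifolds and interiors of compact orientable manifolds.
\end{ex}

The next theorem holds in any dimension. Its proof is an elliptic variant of Grigor'yan's iteration \cite{Gri86}. The point is that a small power of $u$ can serve as a weight, although we have no pointwise bound on $\nabla\log u$.

\begin{thm}\label{criterion}
Let $M$ be complete and let $\kappa\geq1$ be continuous, non-decreasing and satisfy (\ref{test}). Let $u>0$ be locally Lipschitz with
\begin{equation}\label{super}
\Delta u+\kappa(r)|\nabla u|\geq0
\end{equation}
in the weak sense. If $0<v\leq1$ satisfies $(\Delta+1)v=0$, then
\[ \int_M v^2u^{1/3}=\infty. \]
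\end{thm}

\begin{proof}
Write $\|f\|^2=\int_M|f|^2u^{1/3}$. Let $\xi\geq0$ be Lipschitz with compact support. Testing (\ref{super}) with $u^{-2/3}\xi^2$ gives
\[ \tfrac23\|\xi\nabla\log u\|^2\leq\|\xi\nabla\log u\|\big(2\|\nabla\xi\|+\|\kappa(r)\xi\|\big), \]
so that
\begin{equation}\label{hardy}
\tfrac13\|\xi\nabla\log u\|\leq\|\nabla\xi\|+\tfrac12\|\kappa(r)\xi\|.
\end{equation}

Now let $m>0$ and $\xi=v^{1+m/2}\varphi$, where $\varphi\geq0$ is Lipschitz with compact support. Put $A=\|\xi\nabla\log v\|$ and $E=\|v^{1+m/2}\nabla\varphi\|$, so that $\|\nabla\xi\|\leq(1+\frac m2)A+E$. We test the equation for $v$ with $v^{1+m}\varphi^2u^{1/3}$ and apply (\ref{hardy}) to obtain
\begin{align*}
\|\xi\|^2+(1+m)A^2&\leq 2AE+\tfrac13A\|\xi\nabla\log u\|\\
&\leq\big(1+\tfrac m2\big)A^2+A\big(3E+\tfrac12\|\kappa(r)\xi\|\big).
\end{align*}
Therefore,
\begin{equation}\label{cacc}
\|\xi\|^2\leq\frac1{2m}\big(3E+\tfrac12\|\kappa(r)\xi\|\big)^2.
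\end{equation}

Suppose that the measure $v^2u^{1/3}\,d\mathrm{vol}$ is finite and normalize it to a probability measure $\omega$. Let $r_0=1$ and define $r_{k+1}$ by $r_{k+1}=r_k+1/\kappa_k$, where $\kappa_k=\kappa(r_{k+1})$. Then $r_k\to\infty$ and
\[ \int_{r_{k+1}}^{r_{k+2}}\frac{dr}{\kappa(r)}\leq\frac1{\kappa_k^2}, \]
so that $\sum_k\kappa_k^{-2}=\infty$. Set $m_k=13\kappa_k^2$. In (\ref{cacc}), take $m=m_k$ and let $\varphi$ be the function of $r$ which decreases linearly from $1$ to $0$ on $[r_k,r_{k+1}]$. Both $|\nabla\varphi|$ and $\kappa(r)$ are at most $\kappa_k$ on $B_{r_{k+1}}$, hence
\[ \int_{B_{r_k}}v^{m_k}\,d\omega\leq\frac{49\kappa_k^2}{8m_k}\int_{B_{r_{k+1}}}v^{m_k}\,d\omega\leq\frac12\int_{B_{r_{k+1}}}v^{m_k}\,d\omega. \]
Let $a_k\leq1$ be the norm of $v$ in $L^{m_k}(B_{r_k},\omega)$. Since $m_k\leq m_{k+1}$, H\"older's inequality gives $a_k\leq2^{-1/m_k}a_{k+1}$. As $\sum_k1/m_k=\infty$, it follows that $a_0=0$, which contradicts $v>0$.
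\end{proof}

\section{Stochastically Complete Three-Manifolds}

This section is devoted to the proof of the following theorem.

\begin{thm}\label{main}
Let $M$ be a complete, spherically tame three-manifold. If $\Scal\geq-\kappa(r)^2$, where $\kappa$ is positive, continuous, non-decreasing and
\[ \int^\infty\frac{dr}{\kappa(r)}=\infty, \]
then $M$ is stochastically complete.
\end{thm}

Replacing $\kappa$ by $\max\{\kappa,1\}$, we assume that $\kappa\geq1$. The function
\[ \ell(x)=\inf_{y\in M}\Big(\frac1{\kappa(r(y))}+d(x,y)\Big) \]
is $1$-Lipschitz and satisfies $1/\kappa(r+1)\leq\ell\leq1/\kappa(r)$. We put $h_0=14/\ell$.

In this section, a \emph{domain} is a connected, compact, three-dimensional submanifold with smooth boundary. We fix a domain $B$, containing $o$ in its interior, such that every sphere in $M\setminus B$ separates $M$. Let $\cE_B$ be the set of those ends which no sphere separates from $B$. It is closed. We also fix a non-empty set of ends $\cE$ such that
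\begin{equation}\label{E}
\text{either }\cE=\cE_B\text{ or }\cE\text{ consists of a single end.}
\end{equation}
We will show that the diffusion cannot explode into $\cE$.

\subsection{A Boundary Value Problem}
Call a pair $(D,N)$ \emph{admissible} if $D$ is a domain containing the $2$-neighborhood of $B$ and $N$ is a non-empty union of components of $M\setminus D$, each of which is a neighborhood of some end in $\cE$. Given such a pair, let $\Omega=D\setminus\operatorname{int}B$ and let $T_1,\ldots,T_k$ be the components of $\partial D\setminus\partial N$, if there are any. Every component of $\Omega$ meets $\partial B$. We denote by $\mathbf n$ the inward unit normal of $\partial D$ and by $\varrho$ the distance to $\partial D$.

For $0<\epsilon\leq1$, define a function on $D$ by
\[ h=\frac{14}{\min\{\ell,\varrho+\epsilon\}}. \]
Then $h=h_0$ where $\varrho\geq1$. Moreover, $h$ is Lipschitz and
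\begin{equation}\label{h}
h\geq1,\qquad|\nabla h|\leq\frac{h^2}{14},\qquad\Scal\geq-\frac{h^2}{14}.
\end{equation}

We will impose the value zero only on $\partial N$. On the other boundary components we choose the values as large as possible, which keeps the level sets from acquiring extra spheres.

\begin{lem}\label{bvp}
There is a solution $0\leq u\leq1$ of
\begin{equation}\label{pde}
\Delta u+h|\nabla u|=0\quad\text{on }\Omega,\qquad u=1\text{ on }\partial B,\qquad u=0\text{ on }\partial N,
\end{equation}
which belongs to $W^{3,p}(\Omega)$ for all $p<\infty$ and has the following properties:
\begin{enumerate}
\item[(i)] On $\partial D$, the function $u$ is locally constant and $\partial_{\mathbf n}u\geq0$.
\item[(ii)] If $\epsilon$ is small, then $|\nabla u|\leq C_D\epsilon$ on $\partial D$, with $C_D$ independent of $\epsilon$.
\item[(iii)] For almost every $s\in(0,1)$, the set $\Sigma_s=\{u=s\}$ is a closed surface on which $\nabla u\neq0$, and its Euler characteristic is at most $2$.
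\end{enumerate}
\end{lem}

\begin{proof}
A solution of the differential equation, and also the difference of two solutions, satisfies a linear equation $\Delta f+\langle b,\nabla f\rangle=0$ with $|b|\leq h$. Hence the comparison principle, the strong maximum principle and Hopf's lemma apply. By the $W^{2,p}$ estimates and the Leray--Schauder theorem \cite[Chapters 9 and 11]{GT}, for each $c\in[0,1]^k$ there is a unique solution $u_c$ of (\ref{pde}) with $u_c=c_i$ on $T_i$, and $c\mapsto u_c$ is continuous into $C^1(\Omega)$. Schauder theory gives $u_c\in C^{2,\alpha}(\Omega)$. Then $h|\nabla u_c|$ is Lipschitz, so $u_c\in W^{3,p}(\Omega)$.

The set of those $c$ for which $\partial_{\mathbf n}u_c\geq0$ on all $T_i$ is compact and contains $0$. Choose $c$ in this set with $\sum_ic_i$ maximal and let $u=u_c$. Since $u\geq0$, we also have $\partial_{\mathbf n}u\geq0$ on $\partial N$, which gives (i).

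For (ii), choose a collar $\{\varrho\leq\varrho_0\}\subset\Omega$ on which $\varrho$ is smooth and $2\varrho_0|\Delta\varrho|\leq1$. For $\epsilon\leq\varrho_0$, the function $f=\big((\varrho+\epsilon)^2-\epsilon^2\big)/\varrho_0^2$ satisfies
\[ \Delta f+h|\nabla f|\geq(-4+28)/\varrho_0^2>0 \]
on the collar. It vanishes on $\partial D$ and is at least $1$ where $\varrho=\varrho_0$. Thus $u\leq u|_T+f$ on the collar of each component $T$ of $\partial D$. Together with (i), this gives $|\nabla u|\leq2\epsilon/\varrho_0^2$ on $\partial D$.

For (iii), let $0<s<1$. We first prove two claims. In both we use that $u$ cannot be constant on a component of $\{u\neq s\}$ which misses $\partial B$, since that component would then be a whole component of $\Omega$.

\emph{The set $B\cup\{u>s\}$ is connected.} Otherwise, some component of $\{u>s\}$ misses $\partial B$. The maximum of $u$ over this component is attained on some $T_i$. Hopf's lemma gives $\partial_{\mathbf n}u<0$ there, contradicting (i).

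\emph{Every component of $\{u<s\}$ meets $\partial N$.} Otherwise, the minimum of $u$ over some component is attained on some $T_i$. Then $c_i<1$ and $\partial_{\mathbf n}u>0$ on all of $T_i$. Increase $c_i$ slightly. The normal derivative stays positive on $T_i$ by continuity. By the comparison principle, it does not decrease on the other $T_j$. This contradicts the choice of $c$.

By the Morse--Sard theorem for $W^{3,p}$ functions of three variables with $p>3$ \cite{DeP01}, almost every $s$ is a regular value different from all $c_i$. Then $\Sigma_s$ is a closed, orientable $C^2$ surface in the interior of $\Omega$. Suppose that a component $S$ of $\Sigma_s$ is a sphere. It separates $M$, and $B\cup\{u>s\}$ lies on one side by the first claim. The other side $O_S$ contains a component of $\{u<s\}$. By the second claim, it contains a component of $N$. Thus $S$ separates $B$ from an end in $\cE$, and so does any smooth sphere $C^1$-close to $S$.

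If $\cE=\cE_B$, this is impossible. If $\cE$ is a single end, it can happen for at most one $S$. Indeed, the sets $O_S$ are pairwise disjoint, because no $O_S$ meets $\Sigma_s$, which lies in the closure of $\{u>s\}$. Hence at most one component of $\Sigma_s$ is a sphere, and (iii) follows.
\end{proof}

\subsection{The Energy Estimate}
The next lemma is the only place where the scalar curvature enters.

\begin{lem}\label{energy}
There is a constant $C_0$ with the following property. For every admissible pair and every $\eta\in(0,1]$, if $\epsilon$ is small enough, then the function $u$ of Lemma \ref{bvp} satisfies
\[ \int_\Omega(u+\eta)^{-5/3}|\nabla u|^2\leq C_0. \]
\end{lem}

\begin{proof}
Where $\nabla u\neq0$, let $\nu=\nabla u/|\nabla u|$. Let $A$, $H=\dv\nu$ and $K$ be the second fundamental form, the mean curvature and the Gauss curvature of the level set. Here, $K$ is defined by the Gauss equation, and the Gauss--Bonnet theorem holds for closed $C^2$ surfaces by approximation. Equation (\ref{pde}) says that
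\begin{equation}\label{normal}
\nabla^2u(\nu,\nu)=(h-H)|\nabla u|.
\end{equation}
For $s$ as in Lemma \ref{bvp}(iii), set
\[ F(s)=\int_{\Sigma_s}|\nabla u|^2,\qquad P(s)=\int_{\Sigma_s}\big(\tfrac23h-H\big)|\nabla u|. \]
Define $x(s),z(s)\geq0$ and $I(s)$ by
\[ x^2=\int_{\Sigma_s}\big(\tfrac23h-H\big)^2,\qquad z^2=\int_{\Sigma_s}h^2,\qquad I(s)=\int_0^s\big(\tfrac34x^2+\tfrac14z^2\big). \]
Let $H_D$ be the mean curvature of $\partial D$ with respect to $\mathbf n$. By the definition of $h$ and Lemma \ref{bvp}(ii), we can choose $\epsilon$ so small that
\begin{equation}\label{small}
\tfrac23h\geq H_D\ \text{ on }\partial D\qquad\text{and}\qquad\int_{\partial D}|\nabla u|^2\leq\eta^2.
\end{equation}

\emph{Step 1.} We show that
\begin{equation}\label{stern}
I(s)\leq P(s)+4\pi s\quad\text{for almost every }s,\qquad I(1)\leq C_1,
\end{equation}
where $C_1$ does not depend on $(D,N)$, $\eta$ or $\epsilon$. This is a version of the inequality of \cite{Ste22,HKK22}, and we include the computation.

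For $\delta>0$, let $\phi=(|\nabla u|^2+\delta)^{1/2}$ and consider the $W^{1,p}$ vector field
\[ Z_\delta=\frac{\nabla_{\nabla u}\nabla u-(\dv\nabla u)\nabla u}{\phi}+\tfrac23h\nabla u. \]
Bochner's formula and $\dv\nabla u=h|\nabla u|$ give, almost everywhere,
\begin{align*}
\dv Z_\delta={}&\frac{|\nabla^2u|^2-|\nabla\phi|^2}{\phi}+\frac{\Ric(\nabla u,\nabla u)-h^2|\nabla u|^2}{\phi}\\
&+\frac{h|\nabla u|\,\nabla^2u(\nabla u,\nabla u)}{\phi^3}+\tfrac23h^2|\nabla u|+\tfrac23\langle\nabla h,\nabla u\rangle.
\end{align*}
The first term is non-negative. The others are bounded uniformly in $\delta$ and vanish where $\nabla u=0$. Where $\nabla u\neq0$, we use (\ref{normal}), the inequality $|\nabla^2u|^2-|\nabla|\nabla u||^2\geq|A|^2|\nabla u|^2$, and the Gauss equation in the form
\[ |A|^2+\Ric(\nu,\nu)=\tfrac12\big(\Scal+|A|^2+H^2\big)-K\geq\tfrac12\Scal+\tfrac34H^2-K. \]
Together with (\ref{h}) and $\frac13-\frac1{21}-\frac1{28}=\frac14$, they yield
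\begin{align*}
\lim_{\delta\to0}\frac{\dv Z_\delta}{|\nabla u|}&\geq\tfrac12\Scal+\tfrac34H^2-K-hH+\tfrac23h^2-\tfrac23|\nabla h|\\
&=\tfrac34\big(\tfrac23h-H\big)^2+\tfrac13h^2-\tfrac23|\nabla h|+\tfrac12\Scal-K\\
&\geq\tfrac34\big(\tfrac23h-H\big)^2+\tfrac14h^2-K.
\end{align*}
By Lemma \ref{bvp}(iii), $\int_{\Sigma_t}K\leq4\pi$ for almost every $t$. Fatou's lemma and the coarea formula therefore give
\[ \liminf_{\delta\to0}\int_{\{u<s\}}\dv Z_\delta\geq I(s)-4\pi s. \]
We evaluate the left side by the divergence theorem. The outward flux of $Z_\delta$ through $\Sigma_s$ tends to $P(s)$. On a component $T$ of $\partial D$ we have $\nabla u=|\nabla u|\mathbf n$ by Lemma \ref{bvp}(i), so the outward flux through $T$ tends to
\[ -\int_T\big(\tfrac23h-H_D\big)|\nabla u|\leq0. \]
This proves the first part of (\ref{stern}).

The same argument on all of $\Omega$ gives $I(1)\leq4\pi+\int_{\partial B}(\frac23h+|H_B|)|\nabla u|$, where $H_B$ is the mean curvature of $\partial B$. On the $1$-neighborhood of $B$ we have $h=h_0$ and $0\leq u\leq1$. Local boundary estimates thus bound $|\nabla u|$ on $\partial B$ uniformly, which proves the second part.

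\emph{Step 2.} By (\ref{normal}), the $C^1$ vector field $|\nabla u|\nabla u$ has divergence $(2h-H)|\nabla u|^2$ where $\nabla u\neq0$, and zero elsewhere. Hence the function
\[ F_0(s)=F(s)-\int_{\partial D\cap\{u<s\}}|\nabla u|^2 \]
agrees almost everywhere with an absolutely continuous function on $[0,1]$, again denoted by $F_0$, with $F_0(0)=0$ and $F_0'=\int_{\Sigma_s}(2h-H)|\nabla u|$. By (\ref{small}), $F_0\geq F-\eta^2$.

Write $\tau=s+\eta$ and $y=\sqrt F/\tau$. Since $2h-H=(\frac23h-H)+\frac43h$, the Cauchy--Schwarz inequality and (\ref{stern}) give
\[ \frac I\tau\leq xy+4\pi,\qquad\frac{F_0'}\tau\leq\big(x+\tfrac43z\big)y,\qquad\frac{F_0}{\tau^2}\geq y^2-1. \]
Consider the absolutely continuous function
\[ \Psi(s)=\tau^{-2/3}I(s)-\tfrac13\tau^{-5/3}F_0(s). \]
For almost every $s$,
\begin{align*}
\tau^{2/3}\Psi'&=I'-\frac{2I}{3\tau}-\frac{F_0'}{3\tau}+\frac{5F_0}{9\tau^2}\\
&\geq\big(\tfrac34x^2-xy+\tfrac13y^2\big)+\big(\tfrac14z^2-\tfrac49yz+\tfrac29y^2\big)-10.
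\end{align*}
The first bracket is a square. The second is at least $(\frac{\sqrt2}3-\frac49)yz\geq\frac1{40}yz$. Furthermore, $\Psi(0)=0$, $\Psi(1)\leq C_1+1$ and $\int_0^1\tau^{-2/3}ds\leq3$. It follows that
\[ \int_0^1\tau^{-2/3}yz\,ds\leq40(C_1+31). \]
Finally, $\tau yz\geq\int_{\Sigma_s}h|\nabla u|\geq\int_{\Sigma_s}|\nabla u|$, and the coarea formula completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that $\mathbb{P}_o(\zeta<\infty)>0$. Exhaust $M$ by a sequence of domains containing a neighborhood of $o$ and the compact set from (T1). Every end which is not spherical belongs to $\cE_B$ for one of these domains $B$. By (T2), only countably many ends remain. Hence we can choose $B$ and $\cE$ as in (\ref{E}) with
\[ 2a:=\mathbb{E}_o\big[e^{-\zeta};\ \zeta<\infty,\ X_{\zeta-}\in\cE\big]>0. \]

For each $j\geq1$, take a domain $W$ containing $B_j$ and the $2$-neighborhood of $B$. Let $N_j$ be the union of all components of $M\setminus W$ which are neighborhoods of ends in $\cE$. Given a domain $W'$ containing $W$ in its interior, let $D_j$ be the component of $W'\setminus N_j$ which contains $W$. Then $(D_j,N_j)$ is admissible.

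Let $v_j$ solve $(\Delta+1)v_j=0$ on $D_j$, with $v_j=1$ on $\partial N_j$ and $v_j=0$ on the rest of $\partial D_j$. If $\theta$ denotes the hitting time of $\partial D_j$, then
\[ v_j(o)=\mathbb{E}_o\big[e^{-\theta};\ X_\theta\in\partial N_j\big]. \]
A path from $o$ which converges to an end in $\cE$ hits $\partial N_j$ before time $\zeta$, and its trace up to that moment is compact. Therefore, we can choose $W'$ so large that $v_j(o)\geq a$.

Let $u_j$ be the function given by Lemma \ref{energy} for $(D_j,N_j)$ and $\eta=1/j$, extended by $1$ to $B$. The Lipschitz function $U_j=(u_j+1/j)^{1/6}-(1/j)^{1/6}$ vanishes on $\partial N_j$. Hence $v_jU_j^2$ vanishes on all of $\partial D_j$. Using it as a test function in the equation for $v_j$, we get
\begin{equation}\label{finite}
\int_{D_j}v_j^2U_j^2=-\int_{D_j}\big(U_j^2|\nabla v_j|^2+2v_jU_j\langle\nabla v_j,\nabla U_j\rangle\big)\leq\int_{D_j}v_j^2|\nabla U_j|^2\leq\frac{C_0}{36}.
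\end{equation}

Both $u_j$ and $v_j$ take values in $[0,1]$, and the coefficient $h$ in the equation for $u_j$ equals $h_0$ on $B_{j-1}$. By elliptic estimates, along a subsequence, $v_j\to v$ in $C^2_{\mathrm{loc}}(M)$ and $u_j\to u$ in $C^1_{\mathrm{loc}}(M\setminus\operatorname{int}B)$. We have $(\Delta+1)v=0$ and $v(o)\geq a$, so $0<v\leq1$. Likewise, $\Delta u+h_0|\nabla u|=0$ outside of $B$ and $u=1$ on $\partial B$, so $0<u\leq1$.

Extend $u$ by $1$ to $B$. Since $u\leq1$, the distribution $\Delta u$ has a non-negative singular part on $\partial B$. Thus
\[ \Delta u+14\kappa(r+1)|\nabla u|\geq0 \]
weakly on $M$. By (\ref{finite}) and Fatou's lemma, $\int_Mv^2u^{1/3}<\infty$. This contradicts Theorem \ref{criterion}, applied with $14\kappa(r+1)$ in place of $\kappa(r)$. \qed

\begin{rem}
Stochastic completeness descends from a Riemannian cover, and the curvature hypothesis lifts to it. Hence Theorem \ref{main} also holds for non-orientable manifolds whose orientable double cover is spherically tame.
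\end{rem}

\section{Stochastically Incomplete Manifolds}

We now show that none of the hypotheses of Theorem \ref{main} can be relaxed. For the integral test, this is seen from the classical model manifolds, compare \cite{Var83,Gri99}.

\begin{ex}
Let $\kappa$ be positive, continuous and non-decreasing with $\int^\infty dr/\kappa<\infty$, and extend it as a constant to $r<0$. Choose a smooth, non-decreasing $k$, constant for $r\leq\frac12$, with $\kappa(r-1)\leq\sqrt6\,k(r)\leq\kappa(r)$. Solve $\sigma''=k^2\sigma$ with $\sigma(0)=0$ and $\sigma'(0)=1$. Since $(\sigma')^2-1\leq k^2\sigma^2$, the metric $dr^2+\sigma^2g_{S^2}$ on $\R^3$ has $\Scal\geq-6k^2\geq-\kappa^2$.

The Riccati equation gives $\sigma'/\sigma\geq ck(r-1)$ for some $c>0$, and so $\sigma(r)^{-2}\int_0^r\sigma^2\leq C/k(r-2)$. The ratio of the volume of $B_r$ to the area of its boundary is thus integrable, and the manifold is stochastically incomplete by \cite[Corollary 6.8]{Gri99}.
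\end{ex}

\subsection{Conformal Changes}
The remaining examples come from a conformal change which speeds up a diffusion that already escapes at a linear rate.

\begin{lem}\label{conformal}
Let $(M,g_0)$ be complete, with Ricci curvature bounded from below, $\Scal\geq2$ and positive bottom of the spectrum. Then $g_0$ is conformal to a complete, stochastically incomplete metric $g$ with $\Scal\geq1$.
\end{lem}

\begin{proof}
By \cite[Chapter I, Theorem 4.2]{SY94}, there is a smooth function $\rho\geq r$ with $|\nabla\rho|$ and $|\Delta\rho|$ bounded. Let $f=1/(\rho+L)$ and $g=f^2g_0$. This metric is complete because $\rho$ grows at most linearly. As $L\to\infty$, both $\nabla\log f$ and $\Delta\log f$ tend to zero uniformly. Hence $\Scal_g\geq f^{-2}\geq1$ for large $L$.

Let $n=\dim M$. Let $Y_s$ be the minimal diffusion of $g_0$ with respect to the measure $\mu=f^{n-2}\mathrm{vol}_{g_0}$, that is, the one associated to the form $\int|\nabla\varphi|^2d\mu$ on $L^2(\mu)$. The diffusion of $g$ is a time change of $Y$, and its lifetime is $\zeta=\int f(Y_s)^2\,ds$.

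Apply the spectral gap inequality of $g_0$ to $f^{(n-2)/2}\varphi$. For large $L$, this shows that the generator of $Y$ has bottom of the spectrum $\lambda>0$. Start $Y$ with a density in $L^2(\mu)$. By Bishop's theorem, $\mu(B_R)$ grows at most exponentially. So, for small $\epsilon>0$,
\[ \mathbb{P}(Y_s\in B_{\epsilon s})\leq Ce^{-\lambda s}\mu(B_{\epsilon s})^{1/2}\leq C'e^{-\lambda s/2}. \]
Therefore, $\mathbb{E}\,\zeta\leq\int_0^\infty\big((\epsilon s+L)^{-2}+C'e^{-\lambda s/2}\big)ds<\infty$.
\end{proof}

\begin{ex}\label{higher}
Let $n\geq4$. Choose a smooth, concave, non-decreasing function $\sigma_1(s)$ which equals $\sin s$ near $0$ and is eventually constant. Let $\sigma(s)=\epsilon\sigma_1(s/\epsilon)$. On $\R^n=\R\times\R^{n-1}$, with polar coordinates in the second factor, consider
\[ g_0=\cosh^2(s)\,dt^2+ds^2+\sigma(s)^2g_{S^{n-2}}. \]
This metric is complete with bounded curvature. Since $n-2\geq2$, the metric on the second factor has scalar curvature at least $c/\epsilon^2$ with $c>0$. By concavity, $0\leq\tanh(s)\,\sigma'/\sigma\leq1$. Thus $\Scal\geq c/\epsilon^2-2(n-1)\geq2$ for small $\epsilon$.

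The vector field $\tanh(s)\,\partial_s$ has length at most $1$ and divergence at least $1$, so the bottom of the spectrum is at least $\frac14$. By Lemma \ref{conformal}, $\R^n$ carries a complete, stochastically incomplete metric with $\Scal\geq1$.
\end{ex}

\begin{ex}\label{tree}
Let $\mathcal T$ be the \emph{tree of spheres}, that is, the connected sum of copies of $S^3$ along the $3$-regular tree. It is the universal cover of $(S^2\times S^1)\#(S^2\times S^1)$, which admits positive scalar curvature \cite{GL80}. The covering group is free of rank two, so the lifted metric has positive bottom of the spectrum by a theorem of R. Brooks \cite{Bro81}. By Lemma \ref{conformal}, $\mathcal T$ carries a complete, stochastically incomplete metric with $\Scal\geq1$.
\end{ex}

\subsection{The Topological Obstruction}
The tree of spheres accounts for every failure of Theorem \ref{main} in dimension three. Below, a \emph{surgery} at a pair of points means removing small balls around them and joining the two boundary spheres by a tube, compatibly with the orientation.

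\begin{thm}\label{classification}
An orientable three-manifold $M$ admits a complete, stochastically incomplete metric with scalar curvature bounded from below if and only if it is not spherically tame.
\end{thm}

\begin{proof}
One direction follows from Theorem \ref{main}. For the other, assume that $M$ is not spherically tame. We first show that $M$ is obtained from a disjoint union $\mathcal T\sqcup M_0$ by surgeries at a closed, discrete set of points. Here, $M_0$ may be disconnected and may have compact components.

Suppose that (T2) fails. Let $\mathcal S$ be the set of spherical ends all of whose neighborhoods contain uncountably many spherical ends. It omits only countably many spherical ends, so it is non-empty and has no isolated points. Choose three ends in $\mathcal S$ with disjoint closed neighborhoods, each bounded by a sphere. Inside each of these, choose two ends in $\mathcal S$ with disjoint neighborhoods of the same kind. Continue in this way, so that the neighborhoods of the $k$-th generation avoid the $k$-th set of a compact exhaustion.

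The resulting spheres cut $M$ into connected pieces arranged along the $3$-regular tree. Each piece is the connected sum of a three-sphere minus three balls with a manifold without boundary. We let $M_0$ be the disjoint union of these manifolds.

Suppose instead that (T1) fails. Given a domain $W$, choose a compact set $W'\supset W$ such that any two points of $\partial W$ which can be joined in $M\setminus\operatorname{int}W$ can be joined in $W'\setminus\operatorname{int}W$. Take a non-separating sphere outside of $W'$ and a loop which crosses it once. By the choice of $W'$, the loop can be rerouted so as to avoid $W$ without new crossings. A regular neighborhood of the sphere and the loop is a copy of $S^2\times S^1$ minus a ball.

We thus find infinitely many disjoint such copies which converge to a single end. Replacing them by balls gives a connected manifold $M_0$. We recover $M$ from $M_0$ by surgeries at an infinite sequence of pairs of points converging to an end $e$. The result of such surgeries does not depend on the sequence. Indeed, after a perturbation, corresponding points of two sequences can be joined by a locally finite family of disjoint arcs, and pushing along the arcs carries one sequence to the other.

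Now join each three-sphere of $\mathcal T$ to $M_0$ by a surgery, with the feet in $M_0$ converging to $e$. The three-spheres become trivial summands of $M_0$, and the edges of the tree become surgeries at pairs converging to $e$. The result is therefore diffeomorphic to $M$, as required.

It remains to construct the metric. On $\mathcal T$ we use the metric of Example \ref{tree}. By a theorem of R. Greene \cite{Gre78}, $M_0$ has a complete metric with sectional curvatures in $[-1,1]$. Near each surgery point of $M_0$, we interpolate with the round metric in normal coordinates, at a very small scale. The two metrics agree to first order, so the curvature stays uniformly bounded. The scalar curvature is now positive near all surgery points.

By the construction of M. Gromov and H.B. Lawson \cite{GL80}, the surgeries can be carried out inside arbitrarily small balls, with positive scalar curvature on the new parts and with tubes of length at least $1$. The resulting metric on $M$ has scalar curvature bounded from below. We take the radii of the balls to be summable. Then the metric is complete: a path of finite length traverses only finitely many tubes, and the modified balls shorten distances by a finite total amount.

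Let $p>0$ be the probability of explosion on $\mathcal T$ from a point which is not a surgery point. Since $\mathcal T$ is transient and its Green function is infinite on the diagonal, the probability of ever hitting a ball around a given surgery point tends to zero with the radius. Choose the balls so that these probabilities sum to less than $p/2$. With probability at least $p/2$, the diffusion then explodes without meeting any of them. Hence $M$ is stochastically incomplete.
\end{proof}

\section{Concluding Remarks}

\subsection{Volume Growth}
Theorem \ref{main} is not a consequence of Grigor'yan's volume criterion. Start with a capped cylinder, and attach finitely many unit three-spheres to each segment of length one by short Gromov--Lawson necks. This yields complete metrics on $\R^3$ with positive scalar curvature and arbitrarily fast volume growth. The attached spheres play the role of the end vertices in \cite[Section 4.1]{Woj11}: they add volume, but a particle which enters one has to come back. In our proof, such regions are discounted by the factor $v^2$ in (\ref{finite}).

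\subsection{The Rate of Escape}
Suppose that $M$ is diffeomorphic to $\R^3$ and $\Scal\geq-6$. In view of the spectral bound of \cite{MW24}, it is natural to ask whether $\liminf_{t\to\infty}r(X_t)/t\leq2$ almost surely, with the value $2$ attained on hyperbolic space. Our estimates do not give this constant, and we leave the question open.

\end{document}
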